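# Maximally stretched laminations for Hitchin representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be a Hitchin representation of a closed surface group into $\mathrm{SL}_n(\mathbb R)$, and let $\sigma$ be any representation into $\mathrm{SL}_n(\mathbb C)$ whose eigenvalues are not dominated by those of $\rho$. We prove that the geodesics which $\sigma$ stretches most, relative to $\rho$, form a geodesic lamination on a finite branched cover of the surface. This extends to higher rank the lamination theorems of Thurston and Guéritaud–Kassel. We also prove that a cover is needed for every $n\ge3$: simple closed curves compute none of the Thurston-type metrics of the Hitchin component. The lamination is obtained by playing total positivity against a trace inequality.

## 1. Introduction

In 1986 Thurston [Thu] proposed to compare two hyperbolic metrics on a closed surface $S$ by the supremum, over all closed curves, of the ratio of their lengths. He discovered that the supremum may be restricted to simple curves, and that it is realized on a canonical geodesic lamination. Most of the geometry of his asymmetric metric rests on this *maximally stretched lamination*. Guéritaud and Kassel [GK] later allowed the second metric to be replaced by a representation into $\mathrm{PO}(d,1)$, possibly not discrete. They obtain a lamination when the stretch factor is greater than one.

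In higher rank, the role of Teichmüller space is played by the Hitchin component. Carvajales, Dai, Pozzetti and Wienhard [CDPW] extended Thurston's metric to it, with one metric for each suitable length function. Their construction is dynamical, and it leaves open whether Thurston's structure theorem survives: *do simple curves compute the supremum, and do the maximally stretched geodesics form a lamination?*

Related questions have been studied for products of Fuchsian representations by Danciger–Guéritaud–Kassel [DGK], Nolte [Nol] and Canary–Kim [CK]. Bobb and Farre [BF] obtain a lamination when a real character is compared with a convex projective structure. For metrics of variable negative curvature, Dai and Knieper [DK] show that the maximally stretched set need not be related to laminations. To our knowledge, no structure theorem was available for a pair of Hitchin representations with $n\geq 3$.

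### 1.1. Main results

Let $S=\Gamma\backslash\mathbb H^2$ be a closed oriented surface with an auxiliary hyperbolic metric, and let $\ell(\gamma)$ be the translation length of $\gamma\in\Gamma$. For a representation $\sigma:\Gamma\to\mathrm{SL}_n(\mathbb C)$, let $\lambda_1^\sigma(\gamma)\ge\dots\ge\lambda_n^\sigma(\gamma)$ be the logarithms of the moduli of the eigenvalues of $\sigma(\gamma)$. Put
$$\omega_k^\sigma=\lambda_1^\sigma+\dots+\lambda_k^\sigma,\qquad \alpha_k^\sigma=\lambda_k^\sigma-\lambda_{k+1}^\sigma=2\omega_k^\sigma-\omega_{k-1}^\sigma-\omega_{k+1}^\sigma .$$
Given a Hitchin representation $\rho:\Gamma\to\mathrm{SL}_n(\mathbb R)$, set $L_0=L_n=0$ and
$$L_k=\sup_{\gamma\ne1}\frac{\omega_k^\sigma(\gamma)}{\omega_k^\rho(\gamma)}\qquad(1\le k\le n-1).$$
The number $\max_kL_k$ is the least $L$ such that the vector $\lambda^\sigma(\gamma)$ is majorized by $L\lambda^\rho(\gamma)$ for every $\gamma$. We say that $\rho$ *dominates* $\sigma$ if this number is at most $1$. We call $k$ a *peak index* if
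$$L_k>1\quad\text{and}\quad L_k\ge\max(L_{k-1},L_{k+1}).$$
If $\rho$ does not dominate $\sigma$, every index realizing $\max_k L_k$ is a peak index.

An oriented geodesic of $\mathbb H^2$ is *maximally stretched* for the index $k$ if it is a limit of oriented axes of elements $\gamma_m\in\Gamma$ with
$$\ell(\gamma_m)\to\infty\quad\text{and}\quad L_k\,\omega_k^\rho(\gamma_m)-\omega_k^\sigma(\gamma_m)\to0. \tag{1}$$
The unit vectors tangent to these geodesics project to a compact flow-invariant set $\mathcal A_k\subset T^1S$, the *stretch set*. It is an analogue of the Aubry set of Lagrangian dynamics (compare [DK]). It contains every closed geodesic attaining $L_k$. More generally, an invariant probability measure of the geodesic flow realizes $L_k$ as a ratio of Lyapunov exponents exactly when it is supported in $\mathcal A_k$ (Proposition 3.2). We call such measures *maximizing*.

**Theorem 1.1.** *Let $\rho:\Gamma\to\mathrm{SL}_n(\mathbb R)$ be Hitchin, let $\sigma:\Gamma\to\mathrm{SL}_n(\mathbb C)$ be any representation, and let $k$ be a peak index. Then there are a finite branched covering $\pi:\Sigma\to S$ and a nonempty oriented geodesic lamination $\Lambda\subset\Sigma$, disjoint from the ramification points, such that $d\pi$ maps the set of positive unit tangent vectors of $\Lambda$ homeomorphically onto $\mathcal A_k$.*

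Here $\Sigma$ carries the pulled-back metric and may be disconnected. We do not assume that $\sigma$ is Anosov, discrete or irreducible.

**Corollary 1.2.** *Under the same assumptions:*

1. *The set $\mathcal A_k$ consists of finitely many minimal sets and finitely many other orbits, and has Hausdorff dimension one.*
2. *There are only finitely many ergodic maximizing measures.*
3. *The supremum $L_k$ may be restricted to projections of oriented simple closed geodesics of $\Sigma$. The number of these curves of length at most $T$ is bounded by a polynomial in $T$.*

The assumption $L_k>1$ cannot be dropped. Bend a Fuchsian representation $\rho$ into $\mathrm{SL}_2(\mathbb C)$ along a simple closed curve. Then $L_1=1$, and $\mathcal A_1$ contains all closed geodesics missing that curve.

For $n=2$ one can take $\Sigma=S$ by [Thu, GK]. Our second theorem shows that this fails for all $n\geq3$, in every genus. Call *length functional* a linear form $\varphi$ on $\{\lambda\in\mathbb R^n:\sum\lambda_i=0\}$ which is positive when $\lambda_1>\dots>\lambda_n$, and write $\varphi^\sigma=\varphi\circ\lambda^\sigma$. Examples are $\omega_k$, $\alpha_k$ and the Hilbert length $\lambda_1-\lambda_n$.

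**Theorem 1.3.** *Let $n\ge3$ and let $\varphi$ be a length functional. There are $c>1$ and $\gamma_0\in\Gamma\setminus\{1\}$ with the following property. For every $\eta>0$ there are Hitchin representations $\rho,\sigma$ such that $\varphi^\sigma(\gamma_0)\ge c\,\varphi^\rho(\gamma_0)$, whereas*
$$\varphi^\sigma(\gamma)\le(1+\eta)\,\varphi^\rho(\gamma),\qquad \omega_k^\sigma(\gamma)\le(1+\eta)\,\omega_k^\rho(\gamma)$$
*for all $k$ and all simple closed curves $\gamma$ of $S$. The last two inequalities also hold for every invariant measure carried by simple geodesics.*

The metrics of [CDPW] include a normalization by entropy, which multiplies all ratios by the same constant. So none of these metrics is computed by simple curves, and their maximizing measures need not lie on laminations of $S$. This contrasts with the fact that simple curves determine a Hitchin representation in genus at least three [BCL]. Taking $\varphi=\omega_1$ gives pairs to which Theorem 1.1 applies and for which, by Corollary 1.2(3), one cannot take $\Sigma=S$.

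### 1.2. Convex projective structures

For $n=3$, Hitchin representations are the holonomies of convex projective structures on $S$. Let $h_\rho$ be the exponential growth rate of closed curves counted by $\lambda_1^\rho$. By [CDPW, Theorem 1.2],
$$d(\rho,\sigma)=\log\Big(\frac{h_\sigma}{h_\rho}L_1\Big)$$
is an asymmetric distance on the space of these structures. If $\rho\ne\sigma$ and $h_\sigma\le h_\rho$, it follows that $L_1>1$. Moreover $L_1=L_2$, because $\omega_2(\gamma)=\omega_1(\gamma^{-1})$. Hence $1$ is a peak index.

**Corollary 1.4.** *Let $\rho,\sigma$ be distinct convex projective structures on $S$, ordered so that $h_\sigma\le h_\rho$. Then the geodesics which are maximally stretched for $d(\rho,\sigma)$ satisfy the conclusions of Theorem 1.1 and Corollary 1.2.*

The entropy condition holds whenever $\rho$ is hyperbolic [PS]. We make no claim on the structure of $\mathcal A_k$ when $k$ is not a peak index, and we do not know whether $\pi$ can always be chosen unramified.

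### 1.3. The strategy of the proof

Suppose that two maximally stretched geodesics cross at a small angle, and approximate them by axes of elements $\gamma,\delta$. As in Thurston's cut-and-paste argument, we compare $\gamma$ and $\delta$ with $\gamma\delta$. The two geodesics stay close along a long segment. Let $A$ be its length, measured with $\alpha_k^\rho$, and consider the quantity
$$1-\frac{\operatorname{tr}(\gamma\delta)}{\operatorname{tr}(\gamma)\operatorname{tr}(\delta)}$$
in the $k$-th exterior power.

For $\rho$, total positivity bounds it below by a multiple of $e^{-A}$. Since $\gamma\delta$ is stretched by at most $L_k$, the same lower bound holds for its modulus for $\sigma$. On the other hand, the numerator $\operatorname{tr}(\gamma)\operatorname{tr}(\delta)-\operatorname{tr}(\gamma\delta)$ depends on the common segment only through the exterior powers of degree $k-1$ and $k+1$. At a peak index this gives an upper bound of order $e^{-L_kA}$. As $L_k>1$, the segment has bounded length.

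A compact family of geodesics with no small angles can then be separated onto finitely many sheets. Bochi and Rams [BR] used a cross-ratio constraint of a similar kind to study optimal products of $2\times2$ matrices.

For Theorem 1.3 we deform a Fuchsian representation inside a pair of pants with very short boundary. Simple geodesics hardly visit the deformed region.

### 1.4. Organization of the paper

Section 2 collects the facts we need on Hitchin representations and proves the lower bound. Section 3 relates the stretch set to maximizing measures. Small angles are excluded in Section 4, and the branched cover is built in Section 5. Section 6 contains the proof of Theorem 1.3.

## 2. Preliminaries on Hitchin representations

### 2.1. Norms along the geodesic flow

We write $g_t$ for the geodesic flow, and $v^\pm\in\partial\mathbb H^2$ for the endpoints of the geodesic of $v\in T^1\mathbb H^2$. Fix $o\in\mathbb H^2$. We say that $x\in\Gamma$ is *near* $v$ if $x\cdot o$ is within distance $\operatorname{diam}S+2$ of the base point of $v$.

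Let $\sigma:\Gamma\to\mathrm{SL}_n(\mathbb C)$ be a representation, and put $\kappa_j^\sigma(\gamma)=\log\|\wedge^j\sigma(\gamma)\|\ge0$. Choose Hermitian norms $|\cdot|_v$ on $\mathbb C^n$ which are continuous in $v$, induce the standard volume, and satisfy $|\sigma(\gamma)z|_{\gamma v}=|z|_v$. For $t\ge0$ define
$$s_j^\sigma(v,t)=\log\sup_{0\neq z\in\wedge^j\mathbb C^n}\frac{|z|_v}{|z|_{g_tv}} .$$
This is a continuous, $\Gamma$-invariant, subadditive cocycle. If $x$ is near $v$, then $|z|_v$ is uniformly comparable to $|\sigma(x)^{-1}z|$. Therefore
$$s_j^\sigma(v,t)=\kappa_j^\sigma(x^{-1}y)+O(1)\quad\text{if $x$ is near $v$ and $y$ is near $g_tv$.} \tag{2}$$
In Sections 2 to 5, the constants $c$, $C$ and $O(1)$ depend only on $S$, the representations and the chosen norms.

### 2.2. Flags and positivity

A representation $\rho:\Gamma\to\mathrm{SL}_n(\mathbb R)$ is *Hitchin* if it can be deformed continuously to the $(n-1)$-th symmetric power of a discrete faithful representation into $\mathrm{SL}_2(\mathbb R)$. We use two properties of such representations.

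**(H1)** (Labourie [Lab].) There is a continuous equivariant map $\xi$ from $\partial\mathbb H^2$ to the complete flags of $\mathbb R^n$, sending distinct points to transverse flags. The lines $E_i(v)=\xi^i(v^+)\cap\xi^{n+1-i}(v^-)$ form a dominated splitting, in the following sense. Choose the norms $|\cdot|_v$ for $\rho$ so that these lines are orthogonal, and let $c_i(v,t)=\log(|e|_v/|e|_{g_tv})$ for $0\ne e\in E_i(v)$. Then
$$c_i(v,t)-c_{i+1}(v,t)\ge t/C-C\qquad(t\ge0).$$
If $v$ is tangent to the oriented axis of $\gamma$, then $E_i(v)$ is an eigenline of $\rho(\gamma)$ and $c_i(v,\ell(\gamma))=\lambda_i^\rho(\gamma)$.

**(H2)** (Fock–Goncharov [FG, Theorem 1.15], with Lusztig's description of positive flags [Lus].) Let $z_+$ and $z_-$ lie in different components of $\partial\mathbb H^2\setminus\{v^+,v^-\}$. Then there is a basis $e_i\in E_i(v)$ in which
$$\xi(z_+)=U_-\,\xi(v^+),\qquad \xi(z_-)=U_+^{-1}\,\xi(v^-),$$
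where $U_-$ is lower unipotent, $U_+$ is upper unipotent, and both are totally positive. This means that every minor not forced to vanish by triangularity is positive.

Fix $k$. We define additive cocycles
$$w_j=c_1+\dots+c_j,\qquad A=c_k-c_{k+1}=2w_k-w_{k-1}-w_{k+1}.$$
By (H1) we have $s_j^\rho=w_j+O(1)$. So (2) gives, for $t\geq0$,
$$w_j(v,t)=\kappa_j^\rho(x^{-1}y)+O(1)\quad\text{if $x$ is near $v$ and $y$ is near $g_tv$.} \tag{3}$$

Let $Q(v)$ be the projection of $\wedge^k\mathbb R^n$ onto $E_1(v)\wedge\dots\wedge E_k(v)$ along the other coordinate lines. If $\ell(\gamma_m)\to\infty$ and the oriented axes of $\gamma_m$ converge to the geodesic of $v$, then (H1) gives, for suitable signs,
$$\pm\, e^{-\omega_k^\rho(\gamma_m)}\wedge^k\rho(\gamma_m)\longrightarrow Q(v). \tag{4}$$

### 2.3. Crossing geodesics

The number $X(v,v')=\operatorname{tr}(Q(v)Q(v'))$ is a cross ratio of four flags. Its position relative to $1$ is known from work of Martone and Zhang [MZ]. We need a quantitative version.

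**Lemma 2.1.** *Let $v,v'$ have the same base point and make an angle $\theta\in(0,\pi/2)$. Define $T$ by $\tanh T=\cos\theta$. Then, for a constant $c>0$,*
$$0<X(v,v')\le\frac1{1+c\,e^{-A(g_{-T}v,\,2T)}} .$$

*Proof.* Apply (H2) with $z_\pm=v'^\pm$. Rescaling by positive numbers, we may assume that the $e_i$ are unit vectors for $|\cdot|_v$. Let $e=e_1\wedge\dots\wedge e_k$, and let $e^*$ be the corresponding coordinate on $\wedge^k\mathbb R^n$. Then
$$Q(v)=e\otimes e^*,\qquad Q(v')=\frac{U_-e\otimes(e^*\circ U_+)}{e^*(U_+U_-e)} .$$
Since $e^*(U_\pm e)=1$, the number $1/X(v,v')$ is the leading $k\times k$ minor of $U_+U_-$. All terms of its Cauchy–Binet expansion are nonnegative. Keeping those indexed by $\{1,\dots,k\}$ and $\{1,\dots,k-1,k+1\}$, we get
$$1/X(v,v')\ge1+(U_+)_{k,k+1}\,(U_-)_{k+1,k}. \tag{5}$$

For $u\in T^1\mathbb H^2$ and $z\ne u^\pm$, work in a basis of $|\cdot|_u$-unit vectors of the lines $E_i(u)$. Let $N_-(u,z)$ be the modulus of the $(k+1,k)$ entry of the unique lower unipotent matrix taking $\xi(u^+)$ to $\xi(z)$. Let $N_+(u,z)$ be the modulus of the $(k,k+1)$ entry of the unique upper unipotent matrix taking $\xi(z)$ to $\xi(u^-)$. These functions are continuous and $\Gamma$-invariant, and they are positive by (H2). Passing from $u$ to $g_tu$ multiplies the $i$-th basis vector by $e^{c_i(u,t)}$, so
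$$N_-(g_tu,z)=e^{A(u,t)}N_-(u,z),\qquad N_+(g_tu,z)=e^{-A(u,t)}N_+(u,z).$$
The product in (5) is therefore
$$N_+(v,v'^-)\,N_-(v,v'^+)=e^{-A(g_{-T}v,\,2T)}\,N_+(g_{-T}v,v'^-)\,N_-(g_Tv,v'^+).$$
By the formula for the angle of parallelism, $g_{\pm T}v$ is based at the orthogonal projection of $v'^\pm$ to the geodesic of $v$. The pairs $(u,z)$ such that $z$ projects to the base point of $u$ form a compact set modulo $\Gamma$. Hence the last two factors are bounded below. ∎

## 3. The stretch set

From now until the end of Section 5, $\rho$ is Hitchin and $\sigma$ is arbitrary. Replacing $\sigma$ by its semisimplification changes neither eigenvalues nor Lyapunov exponents, so **we assume that $\sigma$ is semisimple**. We write $L=L_k$, $\tau=\wedge^k\sigma$ and $s_j=s_j^\sigma$.

### 3.1. From eigenvalues to norms

The next comparison is standard (see [AMS] for a stronger result). We include a short proof.

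**Lemma 3.1.** *There is $C_0\ge0$ such that, for all $j$, $\gamma$, $v$ and $t\ge0$,*
$$\kappa_j^\sigma(\gamma)\le L_j\kappa_j^\rho(\gamma)+C_0,\qquad s_j(v,t)\le L_jw_j(v,t)+C_0 .$$

*Proof.* In characteristic zero, exterior powers of semisimple representations are semisimple. So $\wedge^j\sigma(\Gamma)$ spans a semisimple algebra, on which the form $(M,M')\mapsto\operatorname{tr}(MM')$ is nondegenerate. Choose $x_1,\dots,x_r\in\Gamma$ whose images form a basis of this algebra. Then
$$\|\wedge^j\sigma(\gamma)\|\le C\max_i|\operatorname{tr}\wedge^j\sigma(\gamma x_i)|\le C'\max_ie^{L_j\omega_j^\rho(\gamma x_i)}\le C''e^{L_j\kappa_j^\rho(\gamma)} .$$
The second inequality of the lemma follows from the first by (2) and (3). ∎

### 3.2. Maximizing measures

For a flow-invariant probability measure $\mu$ on $T^1S$, let
$$\omega_k^\sigma(\mu)=\inf_{t>0}\frac1t\int s_k(v,t)\,d\mu,\qquad \omega_k^\rho(\mu)=\int w_k(v,1)\,d\mu .$$
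These are sums of $k$ Lyapunov exponents. For the periodic measure of $\gamma$ they equal $\omega_k^\sigma(\gamma)/\ell(\gamma)$ and $\omega_k^\rho(\gamma)/\ell(\gamma)$. By Lemma 3.1, $\omega_k^\sigma(\mu)\le L\,\omega_k^\rho(\mu)$. The measure $\mu$ is *maximizing* if equality holds.

We shall use the subadditive cocycle
$$f=s_k-Lw_k\le C_0 .$$

**Proposition 3.2.** *Maximizing measures exist, and they are exactly the invariant probability measures supported in $\mathcal A_k$. Moreover $f(v,t)\ge-C_0$ for all $v\in\mathcal A_k$ and $t\ge0$.*

*Proof.* The function $\mu\mapsto\omega_k^\sigma(\mu)-L\omega_k^\rho(\mu)$ is upper semicontinuous and nonpositive, and its supremum over periodic measures is $0$. So it attains the value $0$.

Let $v\in\mathcal A_k$. Take $\gamma_m$ as in (1), and vectors $v_m\to v$ tangent to their axes. For fixed $t$ and large $m$,
$$\omega_k^\sigma(\gamma_m)-L\omega_k^\rho(\gamma_m)\le f(v_m,\ell(\gamma_m))\le f(v_m,t)+C_0 .$$
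Thus $f(v,t)\ge-C_0$. In particular, measures supported in $\mathcal A_k$ are maximizing.

Conversely, let $\mu$ be maximizing. Almost all its ergodic components are maximizing, so we may assume that $\mu$ is ergodic.

*Step 1: $f\ge-C_0$ on the support of $\mu$.* This is the subadditive subordination principle (see Morris [Mor]). If it failed, there would be $t_0,\eta>0$ and an open set of positive measure on which $f(\cdot,t_0)<-C_0-\eta$. A typical orbit segment of large length $t$ contains $N$ disjoint subsegments of length $t_0$ starting in this set, with $N/t$ bounded below. By subadditivity,
$$f(v,t)\le N(-C_0-\eta)+(N+1)C_0=C_0-N\eta .$$
By Kingman's theorem, $\mu$ would not be maximizing.

*Step 2: recurrent vectors of the support lie in $\mathcal A_k$.* Let $v$ be a lift of such a vector. Choose $t_m\to\infty$ and $\gamma_m\in\Gamma$ with $v_m=\gamma_m^{-1}g_{t_m}v\to v$. Then $\gamma_m^{\pm1}o\to v^\pm$, so the axes of $\gamma_m$ converge to the geodesic of $v$, and $\ell(\gamma_m)\to\infty$.

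The map $\wedge^k\rho(\gamma_m)$ sends a $|\cdot|_{v_m}$-unit vector of $\wedge^k\xi^k(v_m^+)$ to a vector of $|\cdot|_v$-norm $e^{w_k(v,t_m)}$. By (4),
$$w_k(v,t_m)-\omega_k^\rho(\gamma_m)\to0. \tag{6}$$

The matrices $M_m=e^{-Lw_k(v,t_m)}\tau(\gamma_m)$ are bounded, because $f\le C_0$. Pass to a subsequence converging to $M$, and define
$$F_j(t)=e^{-Lw_k(v,t)}\sup_{z\neq0}\frac{|M^jz|_v}{|z|_{g_tv}}\qquad(j\ge0,\ t\ge0).$$
Substituting $\tau(\gamma_m)z$ for $z$ gives
$$F_j(t_m+t)=e^{-Lw_k(v_m,t)}\sup_{z\ne0}\frac{|M^jM_mz|_v}{|z|_{g_tv_m}}\longrightarrow F_{j+1}(t).$$
By Step 1, $F_0\ge e^{-C_0}$. By induction, $F_j\ge e^{-C_0}$ for all $j$. At $t=0$ this says that $\|M^j\|_v\ge e^{-C_0}$, so the spectral radius of $M$ is at least $1$.

By continuity of the spectral radius and (6), we get $\liminf(\omega_k^\sigma(\gamma_m)-L\omega_k^\rho(\gamma_m))\ge0$. These numbers are nonpositive, so (1) holds and $v\in\mathcal A_k$.

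Recurrent vectors have full measure and $\mathcal A_k$ is closed. This completes the proof. ∎

## 4. Peak index $\Longrightarrow$ No small angles

The goal of this section is the following estimate.

**Proposition 4.1.** *If $k$ is a peak index, there is $\theta_0>0$ such that any two distinct vectors of $\mathcal A_k$ with the same base point make an angle at least $\theta_0$.*

We first prove the trace inequality.

**Lemma 4.2.** *Let $H\in\mathrm{SL}_n(\mathbb C)$, $W=\wedge^kH$ and $N=\binom nk$. For any endomorphisms $P,P'$ of $\wedge^k\mathbb C^n$,*
$$|\operatorname{tr}(WP)\operatorname{tr}(WP')-\operatorname{tr}(WPWP')|\le2N^2\,\|\wedge^{k-1}H\|\,\|\wedge^{k+1}H\|\,\|P\|\,\|P'\| .$$

*Proof.* Let $\iota$ exchange the two factors of $\wedge^k\mathbb C^n\otimes\wedge^k\mathbb C^n$. The difference on the left is the trace of $(1-\iota)(W\otimes W)(P\otimes P')$. The operator $(1-\iota)/2$ is the orthogonal projection onto antisymmetric tensors, and it commutes with $W\otimes W$. Hence $\|(1-\iota)(W\otimes W)\|=2\|\wedge^2W\|$.

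If $d_1\ge\dots\ge d_n$ are the singular values of $H$, the two largest singular values of $W$ are $d_1\cdots d_k$ and $d_1\cdots d_{k-1}d_{k+1}$. So $\|\wedge^2W\|=\|\wedge^{k-1}H\|\,\|\wedge^{k+1}H\|$. ∎

*Proof of Proposition 4.1.* Let $v,v'\in T^1\mathbb H^2$ be lifts of vectors of $\mathcal A_k$, with the same base point and making an angle $\theta\in(0,\pi/2)$. Let $T$ be as in Lemma 2.1, and put
$$u=g_{-T}v,\qquad u'=g_{-T}v',\qquad A=A(u,2T),\qquad X=X(v,v')\in(0,1).$$
Choose sequences $\gamma_m$ and $\delta_m$ satisfying (1) for the geodesics of $v$ and $v'$. Set
$$R_m=e^{L\omega_k^\rho(\gamma_m)+L\omega_k^\rho(\delta_m)},\qquad D_m=\frac{|\operatorname{tr}\tau(\gamma_m)\operatorname{tr}\tau(\delta_m)-\operatorname{tr}\tau(\gamma_m\delta_m)|}{R_m}.$$
We estimate $D_m$ from both sides.

*Step 1: $\liminf D_m\ge1-X^L$.* For any $\gamma$, the product of the two largest moduli of eigenvalues of $\tau(\gamma)$ is $e^{\omega_{k-1}^\sigma(\gamma)+\omega_{k+1}^\sigma(\gamma)}$. Since $L_{k\pm1}\le L$, this is at most $e^{2L\omega_k^\rho(\gamma)-L\alpha_k^\rho(\gamma)}$. The second largest modulus is at most the square root of this number. Thus
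$$\Big|\,|\operatorname{tr}\tau(\gamma)|-e^{\omega_k^\sigma(\gamma)}\Big|\le N\,e^{L\omega_k^\rho(\gamma)}\,e^{-L\alpha_k^\rho(\gamma)/2}. \tag{7}$$
Both $\alpha_k^\rho(\gamma_m)$ and $\alpha_k^\rho(\delta_m)$ tend to infinity. So (1) and (7) give
$$|\operatorname{tr}\tau(\gamma_m)\operatorname{tr}\tau(\delta_m)|/R_m\to1 .$$

By (4), the matrices $\pm e^{-\omega_k^\rho(\gamma_m)-\omega_k^\rho(\delta_m)}\wedge^k\rho(\gamma_m\delta_m)$ converge to $Q(v)Q(v')$, whose eigenvalues are $X,0,\dots,0$. It follows that
$$\omega_k^\rho(\gamma_m\delta_m)-\omega_k^\rho(\gamma_m)-\omega_k^\rho(\delta_m)\to\log X,\qquad\alpha_k^\rho(\gamma_m\delta_m)\to\infty .$$
We apply (7) to $\gamma_m\delta_m$ and use $\omega_k^\sigma\le L\omega_k^\rho$. This gives $\limsup|\operatorname{tr}\tau(\gamma_m\delta_m)|/R_m\le X^L$, which proves Step 1.

*Step 2: $\limsup D_m\le Ce^{-LA}$, with $C$ independent of $v,v'$.* The distance $d$ between the base points of $g_{\pm T}v$ and $g_{\pm T}v'$ satisfies
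$$\sinh(d/2)=\sinh T\,\sin(\theta/2)=\cot\theta\,\sin(\theta/2)\le1/2,$$
so $d\le1$. Choose $x,y\in\Gamma$ with $x\cdot o$ and $y\cdot o$ within $\operatorname{diam}S$ of the base points of $u$ and $g_{2T}u$. Write
$$h=x^{-1}y,\qquad p_m=y^{-1}\gamma_mx,\qquad q_m=y^{-1}\delta_mx,$$
so that $x^{-1}\gamma_mx=hp_m$ and $x^{-1}\delta_mx=hq_m$.

Let $u_m\to u$ be tangent to the axes of $\gamma_m$. For large $m$ we have $\ell(\gamma_m)\ge2T$, and the elements $x$, $y$, $\gamma_mx$ are near $u_m$, $g_{2T}u_m$, $g_{\ell(\gamma_m)}u_m$ respectively. Since $d\le1$, the same holds for $\delta_m$, with vectors converging to $u'$. By (3) and the additivity of $w_k$,
$$\kappa_k^\rho(h)+\kappa_k^\rho(p_m)=\omega_k^\rho(\gamma_m)+O(1),\qquad\kappa_k^\rho(h)+\kappa_k^\rho(q_m)=\omega_k^\rho(\delta_m)+O(1).$$
Also by (3),
$$2\kappa_k^\rho(h)-\kappa_{k-1}^\rho(h)-\kappa_{k+1}^\rho(h)=A+O(1).$$
Now apply Lemma 4.2 with $H=\sigma(h)$, $P=\tau(p_m)$ and $P'=\tau(q_m)$. Using Lemma 3.1 and $L_{k\pm1}\le L$, we obtain
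$$R_mD_m\le C\exp\Big(L\big[\kappa_{k-1}^\rho(h)+\kappa_{k+1}^\rho(h)+\kappa_k^\rho(p_m)+\kappa_k^\rho(q_m)\big]\Big)\le C'R_m\,e^{-LA}.$$

*Step 3: conclusion.* Lemma 2.1 and the two steps above give
$$\frac{c\,e^{-A}}{1+c\,e^{-A}}\le1-X\le1-X^L\le Ce^{-LA}.$$
As $L>1$, this bounds $A$ from above. By (H1), $T$ is bounded above, and so $\theta$ is bounded below. ∎

## 5. No small angles $\Longrightarrow$ Lamination

### 5.1. Construction of the branched cover

*Proof of Theorem 1.1.* The set $Y=\mathcal A_k$ is compact, and it is nonempty by Proposition 3.2. Fix a Riemannian distance on $T^1S$. By Proposition 4.1, there is $r>0$ such that distinct vectors of $Y$ with the same base point are more than $4r$ apart. By compactness, there is $\varepsilon>0$ such that two vectors of $Y$ whose base points are within $\varepsilon$ are either less than $r$ apart or more than $4r$ apart.

Let $B\subset S$ be a closed set of diameter at most $\varepsilon$. On the vectors of $Y$ based in $B$, being less than $r$ apart is then an equivalence relation. It has finitely many classes, all closed. We call them the *sheets over $B$*.

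Triangulate $S$ by closed triangles of diameter at most $\varepsilon/2$. Let $I(\Delta)$ be the set of sheets over a triangle $\Delta$. If $\Delta$ and $\Delta'$ share an edge, match a sheet over $\Delta$ with a sheet over $\Delta'$ when both lie in the same sheet over $\Delta\cup\Delta'$. This is a bijection from a subset of $I(\Delta)$ to a subset of $I(\Delta')$.

Add elements to the sets $I(\Delta)$ until they all have the same cardinality, and extend each matching to a bijection. Glue the triangles $\Delta\times\{i\}$, for $i\in I(\Delta)$, along their edges according to these bijections. We obtain a closed surface $\Sigma$ and a finite covering $\pi:\Sigma\to S$, branched at most over the vertices.

For $v\in Y$ based at $x\in\Delta$, let $i_\Delta(v)$ be its sheet and put $J(v)=(x,i_\Delta(v))\in\Sigma$. If two adjacent triangles contain $x$, the two sheets of $v$ are matched. So $J$ is well defined and continuous. If $x$ is a vertex, the triangles $\Delta\times\{i_\Delta(v)\}$ close up after one turn around $x$. Hence $J(v)$ is never a ramification point.

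Suppose that $J(v)=J(v')$. Then $v$ and $v'$ have the same base point $x\in\Delta$. As $J(v)$ is unramified, only one copy of $\Delta$ contains it, so $i_\Delta(v)=i_\Delta(v')$. By the choice of $r$, this forces $v=v'$.

Thus $J$ is an embedding, and it lifts the projection $Y\to S$. It sends the orbits of $Y$ to pairwise disjoint simple complete geodesics, with a continuous orientation. So $\Lambda=J(Y)$ is the required lamination. ∎

### 5.2. Consequences

We use the following classical facts about a geodesic lamination on a closed hyperbolic surface.

- It is the union of finitely many minimal sublaminations and finitely many other leaves. Its transverse measures span a finite-dimensional space. Each minimal sublamination is a Hausdorff limit of simple closed geodesics. See [CEG, Bon].
- The pairs of endpoints of its lifted leaves form a set of Hausdorff dimension zero [BS].

We also use that the number of simple closed geodesics grows polynomially with length [BS].

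*Proof of Corollary 1.2.* The metric of $\Sigma$ is hyperbolic with cone angles that are multiples of $2\pi$, so it is locally $\mathrm{CAT}(-1)$. Choose also a smooth hyperbolic metric on each component of $\Sigma$. The two metrics are quasi-isometric on the universal cover, and the two boundaries at infinity are identified by a bi-Hölder map. In both metrics a geodesic is determined by its endpoints, and on compact sets it depends on them in a Hölder continuous way.

Disjoint leaves have unlinked endpoints. So $\Lambda$ straightens, leaf by leaf, to a geodesic lamination $\Lambda'$ of the smooth metric. The first assertion of (1) follows. Moreover, local transversals of $\mathcal A_k$ have Hausdorff dimension zero, so $\mathcal A_k$ has dimension one.

Finite invariant measures on $\mathcal A_k$ correspond linearly and injectively to transverse measures on $\Lambda'$. Distinct ergodic probability measures are linearly independent. With Proposition 3.2, this gives (2).

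For (3), let $Y_0\subset\mathcal A_k$ be a minimal set. Approximate the corresponding sublamination of $\Lambda'$ by simple closed geodesics, and let $\beta_i$ be their geodesic representatives in the cone metric. They converge to $J(Y_0)$. For large $i$ they miss the ramification points, and they are simple because their lifts are unlinked. Since $J(Y_0)$ is oriented, we can orient $\beta_i$ so that the periodic orbits of $\pi(\beta_i)$ converge to $Y_0$. Every limit of their periodic measures $\mu_i$ is then maximizing.

It remains to check that $\omega_k^\sigma(\mu_i)$ passes to the limit. On $\mathcal A_k$, Proposition 3.2 and Lemma 3.1 give
$$(2s_k-s_{k-1}-s_{k+1})(v,t)\ge L\,A(v,t)-C\ge t/C'-C' .$$
So the ratio of the $k$-th and $(k+1)$-th singular values of the cocycle grows uniformly exponentially over $\mathcal A_k$. By Bochi–Gourmelon [BG, Theorem A], such a gap over a compact invariant set is equivalent to a dominated splitting of index $k$.

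A dominated splitting extends to the maximal invariant subset of a closed neighbourhood. For measures $\mu$ on that subset, $\omega_k^\sigma(\mu)$ is the integral of a continuous function, the logarithmic Jacobian along the dominating bundle. Hence $\omega_k^\sigma(\mu_i)/\omega_k^\rho(\mu_i)\to L_k$. The polynomial bound follows by comparing lengths in the two metrics of $\Sigma$. ∎

## 6. Simple curves and the Thurston distance

In this section we prove Theorem 1.3. For a Hitchin representation, $\varphi^\rho$ extends continuously to invariant measures, as a linear combination of the $\omega_k^\rho$. Changing the auxiliary metric only reparametrizes the flow. This affects neither the ratios $\varphi^\sigma/\varphi^\rho$ nor the simplicity of geodesics.

### 6.1. Regluing along a theta graph

Fix a pair of pants $P\subset S$. Choose a continuous family of hyperbolic metrics $S_\varepsilon$ in which the three boundary curves of $P$ have length $\varepsilon$. The seams cut $P$ into two right-angled hexagons. Join their centres by three geodesic edges, one across each seam. This gives a theta graph $\Theta_\varepsilon$, whose complement in $P$ consists of three annuli.

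As $\varepsilon\to0$, the neighbourhoods of any fixed radius of $\Theta_\varepsilon$ converge to those of a theta graph $\Theta_0$ in the thrice-punctured sphere $P_0$. Let $j_\varepsilon$ be a continuous family of lifts to $\mathrm{SL}_2(\mathbb R)$ of the holonomies, based at a vertex of $\Theta_\varepsilon$, and put $\rho_\varepsilon=\mathrm{Sym}^{n-1}j_\varepsilon$. On $\pi_1P$ they converge to representations $j_0$ and $\rho_0$.

Cut the flat bundle of $\rho_\varepsilon$ along $\Theta_\varepsilon$, and reglue it along the $i$-th edge by a parallel automorphism $h_i$ of determinant one. We view $h_i$ as a matrix at the first vertex. The new bundle is flat provided that the product around each vertex is trivial:
$$h_1h_2h_3=1,\qquad(a_1^{-1}h_1a_1)(a_2^{-1}h_2a_2)h_3=1 .$$
Here $a_1,a_2$ are the images under $\rho_\varepsilon$ of a free basis of $\pi_1P$. Eliminating $h_3$ leaves one equation:
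$$a_1^{-1}h_1a_1\,a_2^{-1}h_2a_2\,(h_1h_2)^{-1}=1. \tag{8}$$

The differential of the left side at $h_1=h_2=1$ is
$$(x_1,x_2)\mapsto(\mathrm{Ad}\,a_1^{-1}-1)x_1+(\mathrm{Ad}\,a_2^{-1}-1)x_2 .$$
The orthogonal of its image for the Killing form is the centralizer of $a_1,a_2$ in $\mathfrak{sl}_n$. This is zero for every $\varepsilon\ge0$, by Schur's lemma. By the implicit function theorem, for small $\varepsilon\ge0$ the solutions of (8) near the identity form a ball of dimension $n^2-1$, which varies continuously with $\varepsilon$.

This regluing changes the internal parameters of the pair of pants, familiar from [Gol, FG], and keeps its boundary holonomy. We check that $\varphi$ detects the change.

**Lemma 6.1.** *Let $n\ge3$. For $\varepsilon=0$ there are solutions of (8), arbitrarily close to the identity, whose holonomy $\sigma_0:\pi_1P\to\mathrm{SL}_n(\mathbb R)$ satisfies $\varphi^{\sigma_0}(\gamma_0)\ne\varphi^{\rho_0}(\gamma_0)$ for some nonperipheral $\gamma_0\ne1$.*

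*Proof.* Suppose that a solution gives a flat bundle isomorphic to the original one. On each of the three annuli, the isomorphism is an element $z_i$ of the centralizer in $\mathrm{GL}_n(\mathbb R)$ of the peripheral holonomy. That holonomy is regular unipotent up to sign, so its centralizer has dimension $n$.

Each $h_i$ is the quotient of the elements $z_j$ on the two sides of its edge. So the $z_j$ have equal determinants, and multiplying them by a common scalar does not change the $h_i$. Such solutions therefore form a set of dimension at most $3n-3<n^2-1$. We can thus choose a small solution for which $\sigma_0$ is not conjugate to $\rho_0$. Being close to $\rho_0$, the representation $\sigma_0$ is absolutely irreducible.

After twisting by sign characters, we may assume that $j_0$, $\rho_0$ and $\sigma_0$ send two peripheral generators to regular unipotent matrices. Let $G$ be the Zariski closure of $(j_0,\sigma_0)(\pi_1P)$ in $\mathrm{SL}_2\times\mathrm{SL}_n$. It is generated by unipotent one-parameter groups and acts completely reducibly on $\mathbb C^2\oplus\mathbb C^n$. So it is connected and semisimple. It surjects onto $\mathrm{SL}_2$, and its Lie algebra is $\mathfrak{sl}_2\oplus\mathfrak k$, where $\mathfrak k$ is the kernel of this projection.

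If $\mathfrak k=0$, then $\sigma_0$ factors through an irreducible representation of $\mathrm{SL}_2$ and is conjugate to $\rho_0$. Hence $\mathfrak k\ne0$. Write the irreducible module $\mathbb C^n$ as $V\otimes W$, with $\mathfrak{sl}_2$ acting on $V$ and $\mathfrak k$ acting on $W$. Then $\dim W\ge2$. A tensor product of unipotent matrices has Jordan blocks of size at most $\dim V+\dim W-1$. Since the image of $\sigma_0$ contains a regular unipotent matrix, $\dim V=1$. Therefore $G=\mathrm{SL}_2\times K$ with $K\subset\mathrm{SL}_n$.

By Benoist's theorem [Ben], the closure of the union of the rays through the Jordan projections of a Zariski dense subgroup of $G$ has nonempty interior. Now $\varphi^{\rho_0}$ is a positive multiple of $\lambda_1^{j_0}$. If $\varphi^{\sigma_0}=\varphi^{\rho_0}$, then on this cone the $\mathrm{SL}_2$ coordinate is a function of the $K$ coordinates, which is impossible. So the two lengths differ at some $\gamma_0$. Both vanish on peripheral elements, so $\gamma_0$ is not peripheral. ∎

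Fix a solution as in Lemma 6.1, small enough for Lemma 6.2 below, and continue it to solutions for small $\varepsilon>0$. These define representations $\sigma_\varepsilon:\Gamma\to\mathrm{SL}_n(\mathbb R)$. They are Hitchin, because a path of solutions joins them to $\rho_\varepsilon$. By construction,
$$\lim_{\varepsilon\to0}\frac{\varphi^{\sigma_\varepsilon}(\gamma_0)}{\varphi^{\rho_\varepsilon}(\gamma_0)}=\frac{\varphi^{\sigma_0}(\gamma_0)}{\varphi^{\rho_0}(\gamma_0)}\ne1. \tag{9}$$

### 6.2. The effect on lengths

Define a continuous function on $S_\varepsilon$ by $\psi_\varepsilon=\max\big(0,\min(1,4-\operatorname{dist}(\cdot,\Theta_\varepsilon))\big)$.

**Lemma 6.2.** *There is $\delta>0$, independent of small $\varepsilon$, with the following property. If $\|h_i-1\|\le\delta$ for $i=1,2,3$, then for every $k$ and every invariant probability measure $\mu$ on $T^1S_\varepsilon$,*
$$|\omega_k^{\sigma_\varepsilon}(\mu)-\omega_k^{\rho_\varepsilon}(\mu)|\le\int\psi_\varepsilon\,d\mu .$$

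*Proof.* Both sides are continuous in $\mu$, and periodic measures are dense. So it suffices to treat a closed geodesic $\gamma$. Replace it by a power if necessary, and cut it into segments of equal length $s\in[1,2]$.

In the frame given by the geodesic, $\rho_\varepsilon(\gamma)$ is up to sign a product of copies of
$$D=\operatorname{diag}\big(e^{(n+1-2i)s/2}\big)_{1\le i\le n},$$
one for each segment. Similarly $\sigma_\varepsilon(\gamma)$ is conjugate to $\pm\prod_jDb_j$, where $b_j$ records the crossings of the $j$-th segment with $\Theta_\varepsilon$. If $\gamma$ meets a vertex, we push it off slightly. We have $b_j=1$ if the segment misses $\Theta_\varepsilon$.

The edges of $\Theta_\varepsilon$ have bounded length, and the injectivity radius along them is bounded below. So each $b_j$ is a product of boundedly many conjugates of the $h_i^{\pm1}$ by bounded matrices, uniformly in $\varepsilon$. For small $\delta$ this gives $\|\wedge^kb_j-1\|\le1/10$.

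Write vectors of $\wedge^k\mathbb R^n$ as $z_0e+z'$, where $e$ is the unit top eigenvector of $\wedge^kD$ and $z'\perp e$. The top eigenvalue of $\wedge^kD$ exceeds the others by a factor at least $\exp(1)$. Hence each $\wedge^k(Db_j)$ preserves the cone $\{|z'|\le z_0\}$. On this cone it multiplies $z_0$ by the top eigenvalue of $\wedge^kD$, times a factor in $[1/2,2]$ which equals $1$ if $b_j=1$.

The cone has nonempty interior, so the growth of its vectors under iteration of the product computes the spectral radius. Therefore
$$|\omega_k^{\sigma_\varepsilon}(\gamma)-\omega_k^{\rho_\varepsilon}(\gamma)|\le\log2\cdot\#\{j:b_j\ne1\}\le\int_\gamma\psi_\varepsilon .$$
The last inequality holds because a segment with $b_j\ne1$ has length at least $1$ and lies in $\{\psi_\varepsilon=1\}$. ∎

**Lemma 6.3.** *As $\varepsilon\to0$, we have $\int\psi_\varepsilon\,d\mu\to0$, uniformly over invariant probability measures $\mu$ on $T^1S_\varepsilon$ carried by simple geodesics.*

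*Proof.* Otherwise a sequence of such measures converges, on compact sets, to a nonzero finite flow-invariant measure on $T^1P_0$. Transverse self-intersections persist under perturbation, so the limit is carried by simple geodesics. By Poincaré recurrence, one of these geodesics is recurrent. But the thrice-punctured sphere has only six simple complete geodesics, and each has both ends in cusps. ∎

*Proof of Theorem 1.3.* On invariant probability measures of $T^1S_\varepsilon$, the functions $\omega_k^{\rho_\varepsilon}$ and $\varphi^{\rho_\varepsilon}$ are positive constants independent of $\varepsilon$. By Lemmas 6.2 and 6.3, the ratios $\omega_k^{\sigma_\varepsilon}/\omega_k^{\rho_\varepsilon}$ and $\varphi^{\sigma_\varepsilon}/\varphi^{\rho_\varepsilon}$ tend to $1$, uniformly on measures carried by simple geodesics. This includes simple closed curves.

If the limit in (9) is greater than $1$, take $(\rho,\sigma)=(\rho_\varepsilon,\sigma_\varepsilon)$ with $\varepsilon$ small. If it is less than $1$, take $(\rho,\sigma)=(\sigma_\varepsilon,\rho_\varepsilon)$. ∎

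## References

[AMS] H. Abels, G. Margulis, G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).

[Ben] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

[BS] J. Birman, C. Series, *Geodesics with bounded intersection number on surfaces are sparsely distributed*, Topology 24 (1985).

[BF] M. Bobb, J. Farre, *Boundary of Anosov coaffine representations*, arXiv:2610.14897.

[BG] J. Bochi, N. Gourmelon, *Some characterizations of domination*, Math. Z. 263 (2009).

[BR] J. Bochi, M. Rams, *The entropy of Lyapunov-optimizing measures of some matrix cocycles*, J. Mod. Dyn. 10 (2016).

[Bon] F. Bonahon, *Geodesic laminations on surfaces*, Contemp. Math. 269 (2001).

[BCL] M. Bridgeman, R. Canary, F. Labourie, *Simple length rigidity for Hitchin representations*, Adv. Math. 360 (2020).

[CEG] R. Canary, D. Epstein, P. Green, *Notes on notes of Thurston*, London Math. Soc. Lecture Note Ser. 111 (1987).

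[CK] R. Canary, D. Kim, *Extremal entropy for products of Fuchsian representations*, arXiv:2609.10325.

[CDPW] L. Carvajales, X. Dai, B. Pozzetti, A. Wienhard, *Thurston's asymmetric metrics for Anosov representations*, arXiv:2210.05292.

[DK] X. Dai, G. Knieper, *Maximal stretch and Lipschitz maps on Riemannian manifolds of negative curvature*, arXiv:2507.02617.

[DGK] J. Danciger, F. Guéritaud, F. Kassel, *Limit cones of multi-Fuchsian representations*, arXiv:2512.04684.

[FG] V. Fock, A. Goncharov, *Moduli spaces of local systems and higher Teichmüller theory*, Publ. Math. IHÉS 103 (2006).

[Gol] W. Goldman, *Convex real projective structures on compact surfaces*, J. Differential Geom. 31 (1990).

[GK] F. Guéritaud, F. Kassel, *Maximally stretched laminations on geometrically finite hyperbolic manifolds*, Geom. Topol. 21 (2017).

[Lab] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

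[Lus] G. Lusztig, *Total positivity in reductive groups*, Progr. Math. 123 (1994).

[MZ] G. Martone, T. Zhang, *Positively ratioed representations*, Comment. Math. Helv. 94 (2019).

[Mor] I. Morris, *Mather sets for sequences of matrices and applications to the study of joint spectral radii*, Proc. London Math. Soc. 107 (2013).

[Nol] A. Nolte, *Flexibility and degeneracy around a theorem of Thurston*, arXiv:2512.04685.

[PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).

[Thu] W. Thurston, *Minimal stretch maps between hyperbolic surfaces* (1986), arXiv:math/9801039.
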